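# Quantitative nondivergence with optimal exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the optimal form of the Kleinbock–Margulis nondivergence estimate when its hypotheses are placed on normalized covolumes. For general good maps a logarithmic factor appears, and we determine its power. For polynomial maps of degree $\ell$ there is no logarithm, and the exponent is $1/\ell$ in every dimension. For unipotent flows on $\mathrm{SL}_k(\mathbb R)/\mathrm{SL}_k(\mathbb Z)$ the exponent $1/k^2$ is thus replaced by the optimal $1/(k-1)$.

## 0. Introduction

Margulis [Mr] proved that unipotent orbits in the space of lattices do not diverge, and Dani [Da] showed that they return to compact sets with high frequency. Kleinbock and Margulis [KM] turned this into a power-law estimate for a wide class of maps. It was extended to general measures in [KLW, KT] and sharpened by Kleinbock [K]. De Saxcé [dS] later gave a new proof using Harder–Narasimhan filtrations. See [BK] for a survey of applications.

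Let $M_k$ be the space of real $k\times k$ matrices, and $\mathfrak P_k$ the set of nonzero primitive subgroups of $\mathbb Z^k$. For $g\in M_k$ and a subgroup $\Gamma$ with basis $v_1,\dots,v_j$, put
$$\|g\Gamma\|=\|gv_1\wedge\dots\wedge gv_j\|,\qquad \delta(g)=\inf_{v\in\mathbb Z^k\smallsetminus\{0\}}\|gv\|,$$
with Euclidean norms. Throughout, $\mu$ is a Radon measure on a metric space $X$, finite on balls, and $B=B(x_0,r_0)$ is a ball centered in $\operatorname{supp}\mu$. We write $\|f\|_{\mu,B}$ for the supremum of $|f|$ on $B\cap\operatorname{supp}\mu$. Federer measures and good functions are recalled in §1.

**Theorem 0.1** [K, Theorem 2.2]. *Let $X$ be $N$-Besicovitch, let $\mu$ be $D$-Federer on $\tilde B=B(x_0,3^kr_0)$, and let $h:\tilde B\to \mathrm{GL}_k(\mathbb R)$ be continuous. Suppose that for all $\Gamma\in\mathfrak P_k$*
$$\|h(\cdot)\Gamma\|\text{ is }(C,\alpha)\text{-good on }\tilde B,\tag{0.1}$$
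$$\|h(\cdot)\Gamma\|_{\mu,B}\ge\rho^{\operatorname{rk}\Gamma}.\tag{0.2}$$
*Then $\mu(\{x\in B:\delta(h(x))<\varepsilon\})\le kC(ND^2)^k(\varepsilon/\rho)^\alpha\mu(B)$ for $0<\varepsilon\le\rho$.*

Condition (0.2), the novelty of [K], concerns the normalized covolumes
$$f_\Gamma(x)=\|h(x)\Gamma\|^{1/\operatorname{rk}\Gamma}.$$
By Minkowski's theorem their infimum is comparable to $\delta(h(x))$. Condition (0.1) is not normalized, and this is costly. If $h$ is a polynomial of degree $\ell$ in one variable, every $f_\Gamma$ is good with exponent $1/\ell$, whereas (0.1) holds in general only with $\alpha=1/(k\ell)$. As far as we know, all later versions of the estimate share this loss.

It is natural to ask whether $\inf_\Gamma f_\Gamma$ obeys the same sublevel estimate as each individual $f_\Gamma$. The next three theorems answer this question.

**Theorem 0.2.** *Let $1\le r\le k$ and $0<\alpha<\beta$. Let $\mu$ be $D$-Federer on $\tilde B=B(x_0,7r_0)$, and let $h:\tilde B\to M_k$ be continuous. Suppose that (0.2) holds, and that*
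$$f_\Gamma\text{ is }(C,\alpha)\text{-good on }\tilde B\text{ if }\operatorname{rk}\Gamma\le r,\text{ and }(C,\beta)\text{-good on }\tilde B\text{ if }\operatorname{rk}\Gamma>r.\tag{0.1$'$}$$
*Then for $0<\varepsilon\le\rho$*
$$\mu(\{x\in B:\delta(h(x))<\varepsilon\})\le \operatorname{const}(k,C,D,\alpha,\beta)\Big(\frac\varepsilon\rho\Big)^{\alpha}\Big(1+\log\frac\rho\varepsilon\Big)^{\frac{r^2-1}3}\mu(B).\tag{0.3}$$

For $r=1$ there is no logarithm. Since (0.1) implies (0.1′) with $r=1$ and $\beta=2\alpha$, this case contains Theorem 0.1 up to the value of the constant. In rank $j\ge2$ the covolume now only needs some exponent greater than $\alpha/j$. No Besicovitch property is required.

The map $\operatorname{diag}(|x|^{1/\alpha},1,\dots,1)$ shows that the exponent $\alpha$ in (0.3) is optimal. So is the power of the logarithm.

**Theorem 0.3.** *Let $2\le r\le k$ and $0<\alpha\le k^{-3}$. Then Theorem 0.2 becomes false if $(r^2-1)/3$ is replaced by any smaller number, even for $\mathrm{GL}_k(\mathbb R)$-valued maps on finite ultrametric spaces.*

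Thus in general the answer to our question is negative. For polynomial maps it is affirmative. Let $\lambda$ denote Lebesgue measure.

**Theorem 0.4.** *Let $h:\mathbb R^d\to M_k$ have polynomial entries of degree at most $\ell$, where $\ell\geq1$. Let $B$ be a ball on which (0.2) holds with $\mu=\lambda$. Then for all $\varepsilon>0$*
$$\lambda(\{x\in B:\delta(h(x))<\varepsilon\})\le\operatorname{const}(d,k,\ell)\,(\varepsilon/\rho)^{1/\ell}\lambda(B).$$

**Corollary 0.5.** *Let $u_x=\exp(xY)$, where $Y\in M_k$ and $Y^{\ell+1}=0$ with $1\le\ell\le k-1$. For all $g\in\mathrm{SL}_k(\mathbb R)$ and $T,\varepsilon>0$,*
$$\lambda(\{x\in[0,T]:\delta(u_xg)<\varepsilon\})\le\operatorname{const}(k)\,(\varepsilon/\delta(g))^{1/\ell}\,T.$$
*If $Y^\ell\neq0$, the exponent $1/\ell$ cannot be increased.*

In particular $1/(k-1)$ works for all unipotent flows. The exponent in [KM, Theorem 5.3] is $1/k^2$.

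Our starting point is borrowed. Submodularity of the covolume makes a subgroup unique when it lies near a strictly concave polygon. This idea underlies Grayson's reduction theory [Gr], the height functions of Eskin, Margulis and Mozes [EMM], and the proof in [dS]. Height functions with rank-dependent exponents appear in [BQ, KKLM, Kh], for averages over groups or self-similar measures. We let the concavity depend on the depth in the cusp, and we gain a summable factor whenever the responsible subgroup changes.

After the preliminaries in §1, we prove Theorem 0.2 in §2, Theorem 0.4 in §3, and Theorem 0.3 in §4. Section 5 improves an estimate of Bernik, Kleinbock and Margulis for curves. Section 6 lists open questions.

## 1. Preliminaries (Federer, good, depth)

Balls are open, and $3I$ is the concentric dilate of $I$. The measure $\mu$ is *$D$-Federer* on $U$ if $\mu(3I)\le D\mu(I)$ whenever $I$ is centered in $\operatorname{supp}\mu$ and $3I\subset U$. A function $f$ is *$(C,\alpha)$-good* on $U$ if
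$$\mu(\{x\in I:|f(x)|<\varepsilon\})\le C(\varepsilon/\|f\|_{\mu,I})^\alpha\mu(I)$$
for all $\varepsilon>0$ and all balls $I\subset U$ centered in $\operatorname{supp}\mu$.

We always take $C\ge1$. Goodness survives decreasing $\alpha$ and taking maxima. At the cost of increasing $C$, it also survives passing to a comparable function. Polynomials of degree at most $\ell$ on $\mathbb R^d$ are $(C_{d,\ell},1/(d\ell))$-good with respect to $\lambda$ [BKM, Lemma 3.2].

We also use the inequality [EMM, Lemma 5.6]
$$\|g(\Gamma\cap\Gamma')\|\,\|g(\Gamma+\Gamma')\|\le\|g\Gamma\|\,\|g\Gamma'\|,\tag{1.1}$$
where $\|g\{0\}\|=1$. It extends to singular $g$ by continuity.

In §§1–2 we assume the hypotheses of Theorem 0.2, with (0.2) in a more flexible form. Fix $0<\rho_1\le\dots\le\rho_k$ and assume that
$$\|h(\cdot)\Gamma\|_{\mu,B}\ge\rho_1\cdots\rho_j\qquad(\Gamma\in\mathfrak P_k,\ j=\operatorname{rk}\Gamma).\tag{1.2}$$
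The letter $K$ denotes positive constants depending only on $k,C,D,\alpha,\beta$, which may change from one occurrence to the next.

Define the *depth* of $\Gamma\in\mathfrak P_k$ of rank $j$, at a point and on a ball, by
$$\nu_x(\Gamma)=-\frac\alpha j\log_2\frac{\|h(x)\Gamma\|}{\rho_1\cdots\rho_j},\qquad \nu_I(\Gamma)=\inf_{x\in I\cap\operatorname{supp}\mu}\nu_x(\Gamma).$$
Then (1.2) says that $\nu_B(\Gamma)\le0$.

Put $\gamma_j=1$ for $j\le r$ and $\gamma_j=\beta/\alpha$ for $j>r$. By goodness on $\tilde B$, each $\nu_x(\Gamma)$ is finite almost everywhere. For every ball $I\subset\tilde B$ centered in $\operatorname{supp}\mu$,
$$\mu(\{x\in I:\nu_x(\Gamma)\ge s\})\le C\,2^{-\gamma_j(s-\nu_I(\Gamma))}\mu(I).\tag{1.3}$$

**Lemma 1.1.** *Let $I\subset J\subset\tilde B$ be balls centered in $\operatorname{supp}\mu$.*

(a) *We have $\nu_J(\Gamma)\le\nu_I(\Gamma)\le\nu_J(\Gamma)+\log_2\big(C\mu(J)/\mu(I)\big)$.*

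(b) *For each $s$, only finitely many $\Gamma\in\mathfrak P_k$ have $\nu_I(\Gamma)\ge s$.*

(c) *Let $\Gamma\ne\Gamma'$ in $\mathfrak P_k$ have rank $j$. Let $\Gamma^-$ be their intersection and $\Gamma^+$ the primitive subgroup they span, of ranks $j-i$ and $j+i$. Then*
$$j\nu_I(\Gamma)+j\nu_I(\Gamma')\le(j-i)\nu_I(\Gamma^-)+(j+i)\nu_I(\Gamma^+)+K,$$
*where the first term on the right is omitted if $i=j$.*

*Proof.* For (a), apply (1.3) to $J$ with $s=\nu_I(\Gamma)$. For (b), note that $h(x)$ is invertible at some $x\in I\cap\operatorname{supp}\mu$.

For (c), inequality (1.1) and the monotonicity of the $\rho_i$ give the same statement for $\nu_x$, with $K=0$. By (1.3) there is $x\in I\cap\operatorname{supp}\mu$ with $\nu_x(\Gamma^\pm)\le\nu_I(\Gamma^\pm)+\log_2(3C)$ for both signs. Use this $x$. ∎

## 2. Concave profiles and quantitative nondivergence

Put
$$Z_T=\{x:\nu_x(\Gamma)>T\text{ for some }\Gamma\in\mathfrak P_k\}.$$

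**Theorem 2.1.** *For all $T\ge0$ one has $\mu(B\cap Z_T)\le K(1+T)^{(r^2-1)/3}\,2^{-T}\mu(B)$.*

Theorem 0.2 follows on taking $\rho_i=\rho$ and $T=\alpha\log_2(\rho/\varepsilon)$.

Call $p=(p_1,\dots,p_k)$ an *$L$-concave profile*, where $L\ge0$, if the numbers $P_0=0$ and $P_j=jp_j$ satisfy
$$2P_j-P_{j-1}-P_{j+1}\ge2jL\qquad(1\le j<k).$$
Let $I$ be a ball centered in $\operatorname{supp}\mu$ with $3I\subset\tilde B$. We say that $I$ *lies below* $p$ if $\nu_I(\Gamma)\le p_{\operatorname{rk}\Gamma}$ for all $\Gamma\in\mathfrak P_k$. A pair $(I,\Gamma)$ with $\operatorname{rk}\Gamma=j$ is *tight* if $I$ lies below $p$ and
$$\nu_I(\Gamma)\ge p_j-L+K_1.$$
The constant $K_1$ is fixed in the next lemma.

**Lemma 2.2.** *For a suitable constant $K_1$, the following holds for every $L$-concave $p$ and every $j$.*

(a) *Each ball forms a tight pair with at most one subgroup of rank $j$.*

(b) *Let $\mathcal F$ be a family of tight pairs $(I,\Gamma)$ with $\operatorname{rk}\Gamma=j$ and $\nu_I(\Gamma)\le a$, whose radii belong to a sequence decreasing to $0$. Then for all $s$*
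$$\mu\Big(\bigcup_{\mathcal F}\{x\in I:\nu_x(\Gamma)\ge s\}\Big)\le K2^{-\gamma_j(s-a)}\mu\Big(\bigcup_{\mathcal F}I\Big).$$

*Proof.* Let $I$ lie below $p$, and let $\Gamma\neq\Gamma'$ have rank $j$. By Lemma 1.1(c) and concavity,
$$j\nu_I(\Gamma)+j\nu_I(\Gamma')\le P_{j-1}+P_{j+1}+K\le2j(p_j-L)+K.$$
So for a suitable constant $K_2$, at most one subgroup of rank $j$ has $\nu_I(\Gamma)\ge p_j-L+K_2$. Put $K_1=K_2+\log_2(CD)$. This gives (a).

For (b), choose pairs $(I',\Gamma')\in\mathcal F$ with disjoint balls greedily, in order of decreasing radius. There are countably many. Each $(I,\Gamma)\in\mathcal F$ satisfies $I\subset3I'$ for some chosen pair. By Lemma 1.1(a),
$$\nu_I(\Gamma')\ge\nu_{3I'}(\Gamma')\ge p_j-L+K_2,$$
so $\Gamma=\Gamma'$. Hence the set in question is covered by the sets $\{x\in3I':\nu_x(\Gamma')\ge s\}$. Apply (1.3), using $\nu_{3I'}(\Gamma')\le a$ and $\mu(3I')\le D\mu(I')$. ∎

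*Proof of Theorem 2.1.* Put $\eta=(1-\alpha/\beta)/k$ and $\sigma=\eta/(3k^2)$, and let $L_0>0$ be chosen later. For $t\ge0$ define
$$L(t)=\min(\sigma t,L_0),\qquad p_j(t)=\phi_jt+b_jL(t),$$
where
$$\phi_j=1,\quad b_j=\frac{r^2-j^2}3\quad(j\le r),\qquad\quad \phi_j=1-\eta\frac{(j-r)(j-r+1)}{2j},\quad b_j=0\quad(j\ge r).$$

The profile $p(t)$ is $L(t)$-concave. Indeed, $2P_j-P_{j-1}-P_{j+1}$ equals $2jL(t)$ for $j<r$, and is at least $\eta t-r^2L(t)\ge2jL(t)$ for $j\ge r$. Also $\alpha/\beta\le\phi_j\le1$, so
$$\gamma_j\big(p_j(t)-p_j(s)\big)\ge t-s\qquad(t\ge s).\tag{2.1}$$
The functions $p_j$ and $L$ are $K$-Lipschitz. No constant $K$ below depends on $L_0$.

Let $\mathcal B$ consist of the balls $B(x,2\cdot3^{-n}r_0)$ with $x\in B\cap\operatorname{supp}\mu$ and $n\ge0$. For $I\in\mathcal B$, let $\operatorname{lev}(I)$ be the least integer $t\ge0$ such that $I$ lies below $p(t)$. It exists by Lemma 1.1(b). The balls with $n=0$ contain $B$, so they have level $0$. The other balls satisfy
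$$\operatorname{lev}(3I)\le\operatorname{lev}(I)\le\operatorname{lev}(3I)+K.$$
Let $E_t$ be the union of the balls of level at least $t$. Put $M(t)=2^t\mu(E_t)/\mu(B)$, so that $M(t)\le D2^t$.

Let $t_0$ be a large integer, and assume that $L(t_0)$ exceeds a large constant. We claim that for all integers $t>t_0$
$$M(t)\le K2^{t_0}+K\sum_{s=t_0}^{t}2^{-L(s)}M(s),\tag{2.2}$$
with $K$ independent of $t_0$.

The set $E_t$ is covered by balls $I\in\mathcal B$ with $\operatorname{lev}(3I)<t\le\operatorname{lev}(I)$. Take such an $I$. Then $\operatorname{lev}(I)\le t+K$, and some $\Gamma$, of rank $j$ say, has $\nu_I(\Gamma)>p_j(t-1)$.

Call a ball $J\in\mathcal B$ in the chain $I,3I,9I,\dots$ *marked* if $\operatorname{lev}(J)\ge t_0$ and $(J,\Gamma)$ is tight for $p(\operatorname{lev}J)$. The ball $I$ is marked because $L(t_0)$ is large, and the last ball of the chain is not marked. Let $J$ be the largest marked ball, and put $s=\operatorname{lev}(J)\in[t_0,t+K]$. Since $3J$ is not marked, one of the following holds:

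1. $s\le t_0+K$ and $\nu_J(\Gamma)\le p_j(s)$;
2. $\nu_J(\Gamma)\le p_j(s)-L(s)+K$.

Moreover $J\subset E_s$, and
$$I\cap\operatorname{supp}\mu\subset\{x\in J:\nu_x(\Gamma)\ge p_j(t-1)\}.$$
Apply Lemma 2.2(b) for each $j$, each $s$ and each alternative. By (2.1), the contribution to $\mu(E_t)$ is at most $K2^{s-t}\mu(E_s)$ in the first case and $K2^{s-t-L(s)}\mu(E_s)$ in the second. The terms with $t<s\le t+K$ are absorbed by the term $s=t$. This proves (2.2).

Now $2^{-L(s)}\le2^{-\sigma s}+2^{-L_0}$. Take $t_0$ to be a large constant, and $L_0=\log_2(1+T)+K'$ with $K'$ a large constant. Then for $t\le T$ the coefficients of the $M(s)$ in (2.2) add up to at most $1/2$. Hence $M(t)\le K$ for all $t\le T$.

Put $t=\lfloor T-b_1L_0\rfloor$. If $t\le0$ the theorem is trivial. Otherwise $p_j(t)\le T$ for all $j$. By continuity, every point of $B\cap Z_T\cap\operatorname{supp}\mu$ is then the center of a ball in $\mathcal B$ of level at least $t$. Therefore
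$$\mu(B\cap Z_T)\le K2^{-t}\mu(B)\le K(1+T)^{b_1}2^{-T}\mu(B),$$
and $b_1=(r^2-1)/3$. ∎

## 3. Polynomial maps

In this section $\mu=\lambda$, and depths are defined with $\alpha=1/\ell$. Constants depend only on $d,k,\ell$. The following statement contains Theorem 0.4.

**Theorem 3.1.** *Let $h:\mathbb R^d\to M_k$ have entries of degree at most $\ell$, and assume (1.2). Then $\lambda(B\cap Z_T)\le K2^{-T}\lambda(B)$ for all $T$.*

It suffices to treat $d=1$. Indeed, Theorem 2.1 with exponent $1/(d\ell)$ provides a point $y\in B\smallsetminus Z_K$. On every segment from $y$ to $\partial B$, condition (1.2) then holds with each $\rho_i$ divided by a constant. Apply the case $d=1$ to these segments, and integrate in polar coordinates around $y$.

So let $d=1$ and $B=[0,1)$, and write $|\cdot|$ for length. Each $f_\Gamma$ is $(C,1/\ell)$-good on $\mathbb R$, so §§1–2 apply with $r=k$. Multiplying all $\rho_i$ by $2^{-\ell t}$ lowers all depths by $t$. We use this shift, and affine changes of variable, freely.

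Put $u(I)=\max_\Gamma\nu_I(\Gamma)$ and $K_0=\log_2C$. For intervals $I\subset J$, Lemma 1.1(a) gives
$$u(J)\le u(I)\le u(J)+\log_2(|J|/|I|)+K_0.\tag{3.1}$$
By Theorem 2.1,
$$u(J)\le t\quad\Longrightarrow\quad|J\cap Z_T|\le K(1+|T-t|)^K2^{t-T}|J|.\tag{3.2}$$
Our task is to remove the polynomial factor from (3.2). We need three lemmas.

For fixed $j$, put $k'=\binom kj$ and $\ell'=j\ell$. Let $H(x)=\bigwedge^jh(x)/(\rho_1\cdots\rho_j)$, acting on $\bigwedge^j\mathbb Z^k=\mathbb Z^{k'}$. It has degree at most $\ell'$. If $w$ is the wedge product of a basis of $\Gamma$, then $\|H(x)w\|=2^{-\ell'\nu_x(\Gamma)}$.

There is a constant $c>0$ such that every interval $J$ with $u(J)\le0$ contains a point $y$ satisfying
$$\|H(y)w_1\wedge\dots\wedge H(y)w_m\|\ge c\quad\text{for all linearly independent }w_1,\dots,w_m\in\mathbb Z^{k'}.\tag{3.3}$$
To see this, use (3.2) to find $y\in J\smallsetminus Z_K$. By reduction theory, $\mathbb Z^k$ has a basis $v_i$ with $\prod\|h(y)v_i\|\le K|\det h(y)|$. The $j$-fold wedge products of the $v_i$ are sent by $H(y)$ to an almost orthogonal basis whose members have norm at least $1/K$. So all nonzero vectors of $H(y)\mathbb Z^{k'}$ have norm at least $1/K$, and Minkowski's theorem gives (3.3).

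In the next two lemmas $A_0$ is a sufficiently large integer constant, and $S\ge1$.

**Lemma 3.2.** *Let $J$ be a dyadic interval with $u(J)\le t$, and let $n\ge0$. The dyadic intervals $I\subset J$ with $|I|=2^{-n}|J|$ and $u(I)\ge t+n-S$ are covered by $K$ intervals of length $2^{A_0S-n}|J|$.*

*Proof.* We may assume that $J=[0,1)$ and $t=0$, and that each $u(I)$ is attained in the same rank $j$. Put $R=2^{\ell'S}$ and $\theta=2^{-n}$. Write $H(x)=\sum H_ix^i$, and take $y$ as in (3.3).

To each $I$ attach a point $z\in I$ and a nonzero $w\in\mathbb Z^{k'}$ with $\sup_I\|Hw\|\le R\theta^{\ell'}$. By equivalence of norms on polynomials, the $i$th Taylor coefficient of $Hw$ at $z$ has norm at most $KR\theta^{\ell'-i}$. Hence
$$\|H_{\ell'}w\|\le KR,\qquad\|(H_{\ell'-1}+\ell'zH_{\ell'})w\|\le KR\theta,\qquad\|H(y)w-(y-z)^{\ell'}H_{\ell'}w\|\le KR\theta.\tag{3.4}$$

Suppose that $w_0,\dots,w_m$ is a minimal linearly dependent family of such vectors, with attached points $z_i$. Then $1\le m\le k'$. After reordering, $\sum a_iw_i=0$ with $\max|a_i|=|a_1|=1$. Apply $H_{\ell'-1}+\ell'z_0H_{\ell'}$ to this relation. By (3.4),
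$$\Big\|\sum_{i\ge1}a_i(z_0-z_i)H_{\ell'}w_i\Big\|\le KR\theta.$$
Put $W=\|H_{\ell'}w_1\wedge\dots\wedge H_{\ell'}w_m\|$. Wedging with $H_{\ell'}w_2\wedge\dots\wedge H_{\ell'}w_m$ gives $|z_0-z_1|W\le KR^{k'}\theta$.

On the other hand, (3.3) and (3.4) give $c\le W+KR^{k'}\theta$. If $W\ge c/2$, it follows that $|z_0-z_1|\le KR^{k'}\theta$. If $W<c/2$, the same bound holds because $R^{k'}\theta\ge1/K$.

Thus vectors whose attached points are pairwise more than $KR^{k'}\theta$ apart are linearly independent. There are at most $k'$ such vectors, and the lemma follows. ∎

**Lemma 3.3.** *Let $\mathcal F$ be a family of dyadic intervals $J\subset[0,1)$ with $u(J)\le t$. Suppose that for each of them there are $\Gamma$ and $z\in J$ with*
$$\nu_J(\Gamma)\ge t-S,\qquad\nu_z(\Gamma)\ge t+A_0S.$$
*Then $\sum_{\mathcal F}|J|\le K\big|\bigcup_{\mathcal F}J\big|$.*

*Proof.* We may assume that $t=0$ and that all the $\Gamma$ have rank $j$. Put $R=2^{\ell'S}$. Let $\Delta(J)\subset\mathbb Z^{k'}$ be the primitive subgroup spanned by all $w$ with $\sup_J\|Hw\|\le R$. It can only grow when $J$ shrinks.

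For $J\in\mathcal F$, one of these vectors is nonzero and has $\|H(z)w\|\le R^{-A_0}$. Hence $\|H(z)\Delta(J)\|\le R^{k'-1-A_0}<c$. Together with (3.3), this shows that $J$ contains a root of the nonconstant polynomial $\|H(\cdot)\Delta(J)\|^2-c^2$.

Let $J^*$ be the largest member of $\mathcal F$ that contains $J$ and has $\Delta(J^*)=\Delta(J)$. A given $J^*$ arises from at most $2k'\ell'$ intervals $J$ of each length. So these $J$ have total length at most $K|J^*|$. Finally, distinct intervals $J^*$ whose groups $\Delta(J^*)$ have equal rank are disjoint. ∎

Now let $N$ be an integer exceeding a large constant, and put
$$q_j=\frac{2N(k^2-j^2)}3,\qquad\tilde u(I)=\max_\Gamma\big(\nu_I(\Gamma)-q_{\operatorname{rk}\Gamma}\big).$$
Then $u-k^2N\le\tilde u\le u$, and $\tilde u$ also satisfies (3.1).

**Lemma 3.4.** *Let $J$ be dyadic with $\tilde u(J)\le t+K_0+1$. Let $I$ run over the maximal dyadic subintervals of $J$ with $\tilde u(I)\ge t+N$, and put $\xi(I)=\log_2(|J|/|I|)-N$. Then*
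$$\sum_I|I|\,2^{\min(\xi(I),N)}\le KN2^{-N}|J|.$$

*Proof.* By maximality and (3.1), each $I$ and all its ancestors lie below the $2N$-concave profile $p_j=t+N+K_0+1+q_j$. Choose $\Gamma$, of rank $j$ say, with $\nu_I(\Gamma)\ge t+N+q_j$. Then $(I,\Gamma)$ is tight.

If $(J,\Gamma)$ is also tight, then $\Gamma$ is determined by $j$, by Lemma 2.2(a). The parent of $I$ contains one of the at most $K$ solutions of $\nu_x(\Gamma)=t+N+q_j$. So there are at most $K$ such $I$ of each length. Since $\xi(I)\ge-K$, they contribute at most
$$K\sum_{\xi\ge-K}2^{-N-\xi+\min(\xi,N)}|J|\le KN2^{-N}|J|.$$

Otherwise, let $J^*$ be the largest dyadic interval between $I$ and $J$ that forms a tight pair with $\Gamma$. It satisfies $\nu_{J^*}(\Gamma)\le p_j-2N+K$. By Lemma 2.2(b), these $I$ have total length at most $K2^{-2N}|J|$. ∎

For $x\in[0,1)$, let $I_n(x)$ be the dyadic interval of length $2^{-n}$ containing $x$. Put $u_n=u(I_n(x))$, and define the *excess* $e_n=n-u_n$. By (3.1),
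$$e_{n+1}\le e_n+1,\qquad e_{n'}\ge e_n-K_0\quad(n'\ge n).$$
The next proposition shows that reaching a large excess early is costly.

**Proposition 3.5.** *Suppose that $u([0,1))\le K_0$. Let $S$ be an integer exceeding a large constant, put $G=S^2$, and let $T\in[G,5G]$ be an integer. Then*
$$|\{x\in[0,1)\cap Z_T:e_{T-G}>2S\}|\le KG^K2^{-T-S}.$$

*Proof.* If $u_0\le-S$, this follows from (3.2). So assume that $e_0<S$, and let $x$ belong to the set in question.

Put $a_0=0$. Let $a_{i+1}$ be the least $n>a_i$ with $e_n\ge e_{a_i}+S$, or $\infty$ if there is none. Then $a_1\le T-G$. Put $A=4A_0+3$.

*Case 1: there is $i\ge1$ with $u_{a_i}\le T$ and $a_{i+1}>a_i+AS$.* Put
$$J=I_{a_{i-1}}(x),\quad J'=I_{a_i}(x),\quad I=I_{a_i+AS}(x),\quad t=\lceil u(J)\rceil,\quad m=a_i-a_{i-1}.$$
Both $|t|$ and $m$ are at most $KG$, so we may fix them at the cost of a factor $KG^2$.

The excess grows by at least $S$ from $J$ to $J'$, and by at most $2S+1$ from $J$ to $I$. Thus
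$$u(J')\le t+m-S,\qquad u(I)\ge t+m+AS-3S.$$
By Lemma 3.2, applied with $3S$, each $J$ admits at most $K$ intervals $J'$. By (3.2), each of them satisfies
$$|J'\cap Z_T|\le KG^K2^{t-T-S}|J|.$$

A subgroup $\Gamma$ attaining $u(I)$ has $\nu_J(\Gamma)\ge t-4S$ and $\nu_I(\Gamma)\ge t+4A_0S$. So Lemma 3.3 applies, with $4S$, to the family of all the $J$. These intervals lie in $Z_{t-1}$, so (3.2) gives $\sum|J|\le KG^K2^{-t}$. Hence Case 1 contributes at most $KG^K2^{-T-S}$.

*Case 2: there is no such $i$.* Then
$$n\ge T-G,\quad n'\ge n+2AS,\quad u_{n'}\le T\quad\Longrightarrow\quad e_{n'}\ge e_n+S-2K_0,\tag{3.5}$$
because $[n,n']$ contains two consecutive terms $a_i$.

Put $N=\lfloor S/(4k^2)\rfloor$ and $m=\lfloor T/N\rfloor-k^2-1$. Let $\tau_0=0$. For $1\le i\le m$, let $\tau_i$ be the least $n$ with $\tilde u(I_n(x))\ge iN$. These numbers are finite on $Z_T$, and
$$iN\le u_{\tau_i}\le iN+k^2N+K_0+1\le T.\tag{3.6}$$
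Put $\xi_i=\tau_{i+1}-\tau_i-N\ge-K$. Iterating Lemma 3.4 and using $m\le KS$, we get
$$\int_{[0,1)\cap Z_T}2^{\sum_{i<m}\min(\xi_i,N)}\,dx\le(KN)^m2^{-mN}\le2^{-T+KS\log S}.\tag{3.7}$$

Put $w=\lceil3AS/N\rceil\le K$. Consider a block of indices $i,\dots,i+w-1$ with $iN\ge T-G/2$ and $i+w\le m$. Then $\tau_i\ge T-G$ and $\tau_{i+w}-\tau_i\ge2AS$. By (3.5) and (3.6), the sum of the $\xi$'s over the block is at least $S-k^2N-K\ge N$. Hence the sum of $\min(\xi,N)$ over the block is at least $N-Kw\ge N/2$.

There are at least $G/(3wN)$ disjoint blocks of this kind, and every other index contributes at least $-K$. So in Case 2 the exponent in the integrand of (3.7) is at least $G/K$. By Markov's inequality, Case 2 contributes at most
$$2^{-T+KS\log S-G/K}\le2^{-T-S}.\qquad∎$$

*Proof of Theorem 3.1.* Let $G$ run over the powers of $4$, starting from a large constant $G_0$. We may assume that $T\ge G_0$ is an integer. Put
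$$Y_G=\{x\in[0,1)\cap Z_T:e_{T-G}\le2\sqrt G\}\quad(G\le T),\qquad Y_G=[0,1)\cap Z_T\quad(G>T).$$
Lemma 3.2 gives $|Y_{G_0}|\le K2^{-T}$. It remains to show that
$$|Y_{4G}\smallsetminus Y_G|\le KG^K2^{-T-\sqrt G}\qquad(G_0\le G\le T),\tag{3.8}$$
since the factors $G^K2^{-\sqrt G}$ are summable.

If $T\le5G$, then (3.8) is Proposition 3.5. If $T>5G$, Lemma 3.2 shows that $Y_{4G}$ meets at most $K$ dyadic intervals $J$ of length $2^{5G-T}$. Here we use $4A_0\sqrt G\le G$.

Rescale each $J$ to $[0,1)$ and lower all depths by $T-5G$. This leaves the excess of every interval unchanged, and replaces $T$ by $5G$. By (3.1), Proposition 3.5 applies, and (3.8) follows. ∎

*Proof of Corollary 0.5.* By Minkowski's theorem at $x=0$, the map $h(x)=u_xg$ satisfies (0.2) with $\rho=\delta(g)/\sqrt k$. Apply Theorem 0.4.

For optimality, choose $e$ with $Y^\ell e\ne0$. The vector $v=T^{-\ell}u_{-T}e$ has a nonzero limit as $T\to\infty$. So it belongs to a unimodular lattice $g\mathbb Z^k$ with $\delta(g)$ bounded below. Moreover $\|u_xv\|=O\big(T^{-\ell}(1+|x-T|)^\ell\big)$. For large $T$ this is less than $\varepsilon$ on a subinterval of $[0,T]$ of length comparable to $\varepsilon^{1/\ell}T$. ∎

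## 4. Optimality of the logarithm

We now prove Theorem 0.3, first for $r=k$. The map $h$ will be the output of a finite random experiment.

Fix an integer $Q$, to be chosen later. Let $T$ be a large integer and put $L=\lceil\log_2T\rceil$. Constants $K$ may depend on $k,\alpha,Q$, but not on $T$. For nonzero $w\in\bigwedge^i\mathbb R^k$, define its depth by $\nu(w)=-\frac\alpha i\log_2\|w\|$.

**Moves.** Let $U$ be the cube of upper triangular unipotent matrices whose entries above the diagonal lie in $[0,1)$. For $\theta\in[1-1/k,1]^k$, let $a_\theta=\operatorname{diag}(a_1,\dots,a_k)$ be defined by $a_1\cdots a_i=2^{-i\theta_i/\alpha}$. All the $a_i$ are at most $1$.

A *move* of type $\theta$ and length $M$ has three steps.

- Toss a fair coin until one tail or $M$ heads have appeared. Let $m$ be the number of heads.
- Choose $n\in U$ by repeatedly picking one of the dyadic children of the current cube, uniformly. Take a corner of the last cube.
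- Multiply the current matrix $g$ on the left by $a_\theta^mn$.

The last cubes are taken so small that on each of them $\|a_\theta^mnw\|$ varies by a factor of at most $2$, for all $w$ and all $m\le M$.

For nonzero $w\in\bigwedge^i\mathbb R^k$, put $s_m=\inf_{n\in U}\nu(a_\theta^mnw)$. We claim that
$$|s_0-\nu(w)|\le K,\qquad0\le s_{m'}-s_m\le\theta_i(m'-m)+K\quad(m'\ge m).\tag{4.1}$$
Only the last inequality needs proof. The $i\times i$ minors in the first $i$ rows of $n$ are linearly independent functions on $U$. So the $e_1\wedge\dots\wedge e_i$ coordinate of $nw$ has supremum at least $\|w\|/K$. In computing $\sup_n\|a_\theta^mnw\|$ up to a constant factor, we may therefore discard the coordinates that $a_\theta$ contracts more strongly than this one. This gives (4.1).

Next, suppose that $m$ and some dyadic subcube of $U$ have been chosen. Let $\zeta\ge0$ be the amount by which the final value of $\nu(a_\theta^mnw)$ exceeds its infimum on that cube. The coordinates of $a_\theta^mnw$ have degree at most $k$ in at most $k^2/2$ variables, and $\alpha\le k^{-3}$. So goodness of polynomials gives
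$$\mathbb P(\zeta\ge z)\le K2^{-2z}.\tag{4.2}$$

**The experiment.** Start with $g=\mathrm{Id}$ and the standard flag $\Gamma_0\subset\dots\subset\Gamma_k$ of $\mathbb Z^k$. Throughout, $g\Gamma_i$ will lie in the span of $e_1,\dots,e_i$. A *round* of index $j\in\{1,\dots,k-1\}$ has three parts.

(i) Make a move of length $T$, with $\theta_j=1-1/k$ and all other $\theta_i=1$.

(ii) Using Minkowski's theorem in $\Gamma_{j+1}/\Gamma_{j-1}$, replace $\Gamma_j$ by a primitive subgroup strictly between $\Gamma_{j-1}$ and $\Gamma_{j+1}$ with
$$\|g\Gamma_j\|^2\le4\|g\Gamma_{j-1}\|\,\|g\Gamma_{j+1}\|.$$
Multiply $g$ on the left by an orthogonal matrix to return the flag to standard position.

(iii) Make a move of length $kL$, with $\theta_j=1$ and all other $\theta_i=1-1/k$. If a tail appeared, the experiment stops after this move.

Play $Q$ rounds, with indices running cyclically through $1,\dots,k-1$. If the experiment has not stopped, finish with a move of length $T$ and type $(1,\dots,1)$.

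Let $X=B$ be the finite set of outcomes, $\mu$ their law, and $h(x)$ the final matrix. Two distinct outcomes that share exactly their first $n$ choices are at distance $4^{-n}$. Balls are then cylinders, and $\mu$ is $2^{k^2}$-Federer.

If the first two tosses are tails, then $h(x)$ and its inverse are bounded. So (0.2) holds with $\rho=1/K$.

**Lemma 4.1.** *For every nonzero $w\in\bigwedge^i\mathbb R^k$, the function $\|h(\cdot)w\|^{1/i}$ is $(K,\alpha)$-good on $X$.*

*Proof.* Condition on a cylinder $I$. Define a number $s_I$ from the current vector $gw$ as follows. During coin tossing, with $m$ heads so far, it is the corresponding $s_m$. During the choice of $n$, it is the infimum of $\nu(a_\theta^mngw)$ over the current cube. At the end of the experiment, it is $\nu(gw)$.

By (4.1), on $I$ we have
$$-K\le\nu(h(x)w)-s_I\le K+\Sigma+Z.$$
Here $\Sigma$ is the sum of $\theta_i$ over all future heads, and $Z$ is the sum of the quantities $\zeta$ over the present and future moves. It suffices to show that $\mathbb P(\Sigma+Z\ge s)\le K2^{-s}$.

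By (4.2), the expectation of $2^{3Z/2}$ given all coin tosses is at most $K$. Since $\Sigma$ depends only on the coins, it is enough to prove that $\mathbb P(\Sigma\ge s)\le K2^{-s}$.

Let $\Sigma_q$ be the contribution of round $q$. One of its two moves has $\theta_i=1$, and the other has $\theta_i=1-1/k$. Hence $\mathbb P(\Sigma_q\ge s)\le K2^{-s}$. The last move obeys the same bound. Furthermore,
$$\mathbb E\big[2^{\Sigma_q};\ \text{no stop in round }q\big]\le\begin{cases}\sum_m2^{-m/k}&\text{if }i=j,\\(T+1)2^{-L}&\text{if }i\ne j,\end{cases}$$
and both quantities are at most $K$. These bounds by $K2^{-s}$ and $K$ also hold for the unfinished part of the current round.

Now split according to the last round or move that is played, and condition on the earlier rounds. This gives $\mathbb P(\Sigma\ge s)\le K2^{-s}$. ∎

*Proof of Theorem 0.3.* Let $y_i$ be $-\frac\alpha i\log_2\|g\Gamma_i\|$ minus the number of heads so far. In a round of index $j$:

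- part (i) leaves $y_i$ unchanged for $i\neq j$;
- part (ii) ensures that $2jy_j\ge(j-1)y_{j-1}+(j+1)y_{j+1}-K$;
- part (iii), if it produces no tail, preserves $y_j$ and lowers every other $y_i$ by $L$.

So after $q$ rounds without a stop,
$$y_i\ge(c_i-q)L-K.$$
Here $(c_1,\dots,c_k)$ starts at $0$, and a round of index $j$ performs the substitution
$$c_j\longmapsto\frac{(j-1)c_{j-1}+(j+1)c_{j+1}}{2j}+1.$$

These substitutions are monotone. Their only common fixed point with $c_k=0$ is $c_j=(k^2-j^2)/3$. Starting from $0$, the iterates increase and stay below this point, so they converge to it. Given $\kappa<(k^2-1)/3$, fix $Q$ so that $c_1>\kappa$ after $Q$ rounds.

Consider the outcomes in which there is no stop, each move (i) has at most $T/(2Q)$ heads, and the last move brings the total number of heads to exactly $T$. For large $T$ there are at least $T^Q/K$ such coin sequences, each of probability at least $2^{-T-Q-1}$.

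On all these outcomes $\delta(h(x))<\varepsilon$, where $\varepsilon^\alpha=K2^{-T-(c_1-Q)L}$. Hence
$$\mu(\{x:\delta(h(x))<\varepsilon\})\ge T^Q2^{-T}/K\ge\varepsilon^\alpha\big(\log(1/\varepsilon)\big)^{c_1}/K.$$
Letting $T\to\infty$ contradicts (0.3) with the power $\kappa$.

If $r<k$, build $h$ in dimension $r$ and use $h\oplus\mathrm{Id}_{k-r}$. A covolume of rank $j$ is then comparable to a maximum of functions $\|h(\cdot)w\|$, with $w\in\bigwedge^i\mathbb Z^r$ and $0\le i\le\min(j,r)$. So (0.2) holds with $\rho=1/K$, and by Lemma 4.1 condition (0.1′) holds with $\beta=\alpha(r+1)/r$. ∎

## 5. An application to metric Diophantine approximation

Theorem 1.4 of [BKM] is a standard tool in approximation on manifolds; see [BDY] for a recent use. For curves it gives the bound below with exponent $1/(2l-1)$.

**Corollary 5.1.** *Let $\mathbf f$ be a smooth map from a neighborhood of $x_0\in\mathbb R$ to $\mathbb R^n$ whose first $l$ derivatives at $x_0$ span $\mathbb R^n$. For every sufficiently short interval $B$ centered at $x_0$, there is $E>0$ with the following property. Let $\theta,\theta'>0$ and $T_1,\dots,T_n\ge1$ satisfy*
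$$\varepsilon:=\max\Big(\theta,\ \Big(\frac{\theta\theta'T_1\cdots T_n}{\max_iT_i}\Big)^{\frac1{n+1}}\Big)\le1.$$
*Then the set of $x\in B$ for which the system*
$$|p+\mathbf f(x)\mathbf q|<\theta,\qquad|\mathbf f'(x)\mathbf q|<\theta',\qquad|q_i|<T_i\quad(1\le i\le n)$$
*has a nonzero integer solution has measure at most $E\varepsilon^{1/l}\lambda(B)$.*

*Proof.* For $v,v'\in\mathbb R^{n+1}$, put $g_v=(1,\mathbf f)v$ and $W_{v,v'}=g_vg_{v'}'-g_v'g_{v'}$. By [BKM, Propositions 3.4 and 4.1], the following hold on a neighborhood of $x_0$, for some $C$:

- all $g_v$ and $g_v'$ are $(C,1/l)$-good;
- all $W_{v,v'}$ are $(C,1/(2l-1))$-good;
- $\sup_B|W_{v,v'}|\ge c\|v\wedge v'\|$, where $c=c(B)>0$.

By nondegeneracy we may also assume that $\sup_B|g_v|\ge c\|v\|$, and that $c\le1$.

Let $h(x)$ send $v=(p,\mathbf q)$ to
$$\big(g_v(x)/\theta,\ g_v'(x)/\theta',\ q_1/T_1,\dots,q_n/T_n\big).$$
Replacing $h$ by $(h^{\mathsf T}h)^{1/2}$ makes it square without changing covolumes.

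Each Plücker coordinate of $h(x)\Gamma$ is a multiple of some $g_v$, $g_v'$ or $W_{v,v'}$. The last type occurs only in rank at least $2$. So (0.1′) holds with $r=1$, $\alpha=1/l$ and $\beta=2/(2l-1)$.

In rank one, $\sup_B\|h(\cdot)\Gamma\|\ge c/\varepsilon$. In rank $j\ge2$, take a nonzero Plücker coordinate of $\Gamma$, with index set in $\{0,\dots,n\}$. Delete two indices from this set, leaving a set $J$ that contains neither $0$ nor a fixed index at which $T_i$ is maximal.

Contracting a multivector representing $\Gamma$ with $e_J$ gives a nonzero integral bivector $v\wedge v'$. One coordinate of $h(\cdot)\Gamma$ is then $\pm W_{v,v'}/(\theta\theta'\prod_{i\in J}T_i)$. Its supremum on $B$ is at least $c\varepsilon^{-n-1}\ge(c/\varepsilon)^j$.

Thus (0.2) holds with $\rho=c/\varepsilon$. A solution of the system forces $\delta(h(x))<\sqrt{n+2}$, and Theorem 0.2 finishes the proof. ∎

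## 6. Open questions

**6.1.** Unlike the constant in Theorem 0.1, our constants have not been made explicit. Diagonal examples show that the constant in Theorem 0.4 must grow at least linearly in $k$. Is polynomial growth enough?

**6.2.** The examples of §4 live on trees, and their determinants vary. We do not know whether the full power $(r^2-1)/3$ is needed for Lebesgue measure, or for maps into $\mathrm{SL}_k(\mathbb R)$ with $r<k$. Nor do we know whether the logarithm disappears for finite-dimensional families of analytic maps, as it does for polynomials.
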